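# Symmetry-Breaking Bifurcation of Static Black Holes in the Einstein–Weinberg–Salam Theory

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that general relativity coupled to the bosonic electroweak theory admits static, asymptotically flat black holes in four dimensions whose only Killing field is the time translation. Solutions of this kind were predicted by Ridgway and Weinberg in 1995 on the basis of a formal expansion. We obtain them by bifurcation from the Reissner–Nordström family, for every magnetic charge $n\ge5$ at which that family has a charged zero mode. No smallness of the couplings is assumed. For their measured values the range is $5\le n\lesssim3\times10^{32}$. The solutions include black holes with dihedral, tetrahedral, octahedral and icosahedral symmetry, and the number of them sharing one mass and charge grows at least linearly in $n$. The same holds for the Georgi–Glashow model. Finally, when the Higgs boson is heavier than the $Z$ boson, the charge is large and gravity is weak, we show that the bifurcating electroweak solutions of least action have no continuous spatial symmetry.

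*Mathematics Subject Classification* (2020): 35B32 · 35Q75 · 37G40 · 58J55 · 83C57

## 1. Introduction

A static electrovacuum black hole with a connected, non-degenerate horizon is spherically symmetric, by Israel's theorem [14]; see [5] for the uniqueness theory and [13] for recent progress in the rotating vacuum case. Ridgway and Weinberg [19] argued that all rotational symmetry can be lost once a massive charged vector field is present. A small magnetic black hole is then unstable [16], [18], and their expansion about the onset of instability pointed to static solutions with only discrete symmetry. The electroweak theory contains such a field, the $W$ boson, which condenses in strong magnetic fields [1]. Maldacena [17] described the resulting "corona" around a magnetic black hole. The problem we address is whether the full field equations have such solutions.

Axisymmetric solutions have been computed numerically, by Hartmann, Kleihaus and Kunz [10] for the Georgi–Glashow model and by Gervalle and Volkov [8] for the electroweak theory. Numerical solutions without axisymmetry are known for a scalar field coupled non-minimally to the Maxwell field [12]. The existence theorems that we know for asymptotically flat black holes with gauge or scalar hair give spherical [21] or axial [4] symmetry. With a negative cosmological constant, asymmetry can be imposed at infinity [2], [6]. Deformed horizons supported by sigma models are studied in [3]. Without gravity, the bifurcation of planar $W$-vortex lattices was proved by Gardner and Sigal [7].

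Let $\kappa/8\pi$ be Newton's constant, and let $e$ and $m$ be the charge and mass of the $W$ boson. We prove that static, asymptotically flat black holes with exactly one Killing field exist for every integer magnetic charge $n\ge5$ satisfying

$$\kappa m^2n^2<2e^2(2n-1).\tag{1.1}$$

This is Theorem 6.3. Theorem 7.1 gives a regime in which the solutions of least action are of this kind. We know of no earlier existence proof for such black holes in any Einstein–Yang–Mills–Higgs theory.

Our strategy comes from the work of Healey and Dharmavaram [11] on lipid vesicles. They remove a reparametrization invariance to obtain an elliptic system on a fixed manifold. They then handle the large null space at the spherical state by passing to fixed-point spaces of subgroups of $O(3)$. Here the invariance group consists of diffeomorphisms and gauge transformations, the domain is not compact, and the null space consists of sections of a line bundle.

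In Section 2 we state the field equations. They degenerate at the horizon, and in Section 3 we remove the degeneracy by working on $\mathbb R^2\times S^2$. In Section 4 we fix the gauge in a way that keeps the variational structure, and we prove that small solutions of the modified system solve the original one.

In Section 5 we compute the null space of the full linearization, including its gravitational part. Section 6 contains the bifurcation theorem and examples. One must also show that the asymmetry of the matter reaches the metric. This follows from a formula for the scalar curvature. In Section 7 we estimate the quartic term of the reduced action uniformly in $n$. Section 8 describes the limits of the results.

**Notation**

We write $d\Omega^2$ and $\Delta_S$ for the metric and Laplacian of the unit sphere, and $L_\xi$ for the Lie derivative. Round brackets and $\|\cdot\|$ denote $L^2$ products and norms, and a star denotes the formal adjoint. Forms are normed so that wedge products of orthonormal covectors have length one. We fix $\alpha\in(0,1)$ and $\delta=3/4$. For the metric and the electromagnetic field, $O(r^{-k})$ includes the bound $O(r^{-k-j})$ on the $j$-th derivatives in use.

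## 2. Static Field Equations

We treat two theories at once. In the *Weinberg–Salam* theory the gauge group is $G=U(2)$ and the Higgs field $\Phi$ takes values in $\mathbb C^2$. In the *Georgi–Glashow* theory $G=SO(3)$ and $\Phi$ takes values in $\mathbb R^3$. The gauge couplings are encoded in an arbitrary invariant inner product on the Lie algebra $\mathfrak g$. The potential is $U=\lambda_H(|\Phi|^2-v^2)^2$, with $\lambda_H,v>0$.

We seek a metric $-N^2dt^2+g_\Sigma$ on $\mathbb R\times\Sigma$, where $N$, $g_\Sigma$, the connection $A$ and the field $\Phi$ are defined on $\Sigma$. For such fields the equations are unchanged by $t\mapsto it$. They are therefore the Euler–Lagrange equations of

$$\mathcal S=\int\Big(-\frac{R_g}{2\kappa}+\frac12|F_A|^2+|d_A\Phi|^2+U\Big)\,dv_g\tag{2.1}$$

at the Riemannian metric $g=N^2dt^2+g_\Sigma$. The Yang–Mills stress tensor is trace-free, so every solution satisfies

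$$R_g=\kappa\,(2|d_A\Phi|^2+4U).\tag{2.2}$$

Fix $\Phi_0$ with $|\Phi_0|=v$. Its stabilizer is a circle, with generator $T$ of period $2\pi$. There is an orthogonal splitting

$$\mathfrak g=\mathbb RT\oplus\mathfrak z\oplus\mathfrak w,$$

where $\mathrm{ad}\,T$ vanishes on $\mathfrak z$ and acts as $i$ on $\mathfrak w\cong\mathbb C$. The space $\mathfrak z$ is a line in the first theory and zero in the second. The Higgs space splits orthogonally as $\mathbb R\Phi_0\oplus\mathfrak z\Phi_0\oplus\mathfrak w\Phi_0$. We put $e=1/|T|$ and $m_H^2=4\lambda_Hv^2$. We define $m^2$ and $m_Z^2$ as the values of $2|X\Phi_0|^2/|X|^2$ on $\mathfrak w$ and $\mathfrak z$.

Let $\mathcal L\to S^2$ be the Hermitian line bundle of degree $n\ge2$, and put $b=n/2$. Its homogeneous connection induces a $G$-connection $A_0$ with curvature $F_0=-bT\,\mathrm{vol}_{S^2}$. We write $d_0=d_{A_0}$, so that $d_0\Phi_0=0$. The "trivial" solutions consist of $A_0$, $\Phi_0$ and the Reissner–Nordström metric

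$$-f\,dt^2+\frac{dr^2}{f}+r^2d\Omega^2,\qquad f=\Big(1-\frac\rho r\Big)\Big(1-\frac{Q^2}{\rho r}\Big),\qquad Q^2=\frac{\kappa b^2}{2e^2}.\tag{2.3}$$

The horizon radius $\rho>Q$ is our bifurcation parameter. Condition (1.1) is equivalent to

$$m^2Q^2<b-\tfrac14.\tag{2.4}$$

By a *static black hole of charge $n$* we mean a solution on this bundle over $\Sigma=(0,\infty)\times S^2$ with two properties. At the outer end, $N$ and $g_\Sigma$ approach their Minkowski values at the rate $O(r^{-\delta})$, and the energy density is integrable. At the inner end, the solution extends analytically across a bifurcate Killing horizon.

## 3. A Singularity-Free Riemannian Description

We use the device of Gibbons and Hawking [9]. Let $\mathcal M=\mathbb R^2\times S^2$, with polar coordinates $(y,\tau)$ on the first factor. Set

$$r=\rho+y^2,\qquad \beta=\frac{2}{f'(\rho)}=\frac{2\rho^3}{\rho^2-Q^2},\qquad g_\rho=\beta^2f\,d\tau^2+\frac{dr^2}f+r^2d\Omega^2.$$

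Then $g_\rho$ is an analytic metric on all of $\mathcal M$, and it depends analytically on $\rho$. Note that $\beta'(\rho)=0$ exactly when $\rho^2=3Q^2$.

*From now on all fields on $\mathcal M$ are invariant under the action of $O(2)$ on $\mathbb R^2$.* In particular they have no components containing a single $d\tau$. On the end of $\mathcal M$ they may be regarded as functions on the exterior of a ball in $\mathbb R^3$, with radial coordinate $y^2$.

Fix a radial cutoff $\chi$ that vanishes near $y=0$ and equals $1$ for large $y$. We write the unknowns as

$$g=g_\rho+s\chi\,d\tau^2+h,\qquad A=A_0+a,\qquad\Phi=\Phi_0+\phi,\qquad u=(h,a,\phi).\tag{3.1}$$

The real number $s$ changes the temperature. We need it only when $\rho^2=3Q^2$.

**Proposition 3.1.** *A solution of the Euler–Lagrange equations of (2.1) on $\mathcal M$ that is analytic near $y=0$ gives a static Lorentzian solution that extends analytically across a bifurcate Killing horizon.*

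**Proof.** Use Cartesian coordinates $x_1,x_2$ on $\mathbb R^2$. By invariance, the fields are built from $dx_1^2+dx_2^2$, $x_1dx_1+x_2dx_2$ and tensors on $S^2$, with coefficients analytic in $x_1^2+x_2^2$. The substitution $x_2=ix_0$ gives real analytic fields, with Lorentzian metric, near $\{x_1^2=x_0^2\}$. They solve the equations by analytic continuation. The rotation $\partial_\tau$ becomes the boost, and the wedge $x_1>|x_0|$ is the static region. □

We call $h$ and the $T$-component of $a$ *massless*, and the other components of $u$ *massive*. By the orthogonality of the splittings in Section 2, the integrand of (2.1) has no term linear in the massive fields, whatever the massless fields may be.

The infinitesimal symmetries at the trivial solution give the operators

$$\mathcal K\xi=L_\xi g_\rho,\qquad\mathcal G\lambda=(-d_0\lambda,\ \lambda\Phi_0).$$

Products and adjoints on $\mathcal M$ refer to $g_\rho$, with $|u|^2=|h|^2+|a|^2+2|\phi|^2$.

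## 4. Abstract Formulation

Let $C^{k,\alpha}_\gamma$ be the usual scale-invariant weighted Hölder space of fields that are $O(r^{-\gamma})$. Let $\mathcal X$ consist of those $u$ whose massless part lies in $C^{2,\alpha}_\delta$ and whose massive part lies in $r^{-3}C^{2,\alpha}$, the latter with the unscaled Hölder norm. Define $\mathcal Y$ likewise with $C^{0,\alpha}_{\delta+2}$ and $r^{-3}C^{0,\alpha}$.

For any tensor bundle, let $\mathcal H$ be the completion of the compactly supported fields in the norm $\|\nabla u\|+\|u/r\|$. Since $\delta>1/2$, we have $C^{2,\alpha}_\delta\subset\mathcal H$ and $C^{0,\alpha}_{\delta+2}\subset\mathcal H^*$.

**Lemma 4.1.** *Let $\mathcal A$ be a formally self-adjoint, $O(2)$-invariant, second-order elliptic operator on $\mathcal M$ with smooth coefficients. Suppose that on the end*

$$\mathcal A=\mathcal A_\infty+O(r^{-1})\partial^2+O(r^{-2})\partial+O(r^{-3}),$$

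*where $\mathcal A_\infty$ is elliptic and homogeneous, with constant coefficients on $\mathbb R^3$.*

*(a) The maps $\mathcal A:\mathcal H\to\mathcal H^*$ and $\mathcal A:C^{2,\alpha}_\delta\to C^{0,\alpha}_{\delta+2}$ are Fredholm of index zero. They have the same null space, and each range is its annihilator.*

*(b) If $\mathcal Au=0$ and $u=O(r^{1-\delta})$, then $u=\mathrm{const}+O(r^{-\delta})$.*

**Proof.** Interior estimates, together with the Fourier transform for $\mathcal A_\infty$, give

$$\|u\|_{\mathcal H}\le C\big(\|\mathcal Au\|_{\mathcal H^*}+\|u\|_{L^2(r\le R)}\big)$$

for some $R$. With self-adjointness, this proves (a) on $\mathcal H$.

Suppose $\mathcal Au\in C^{0,\alpha}_{\delta+2}$, and either $u\in\mathcal H$ or $u=O(r^{1-\delta})$. In the first case, scaled interior estimates give $u=O(r^{-1/2})$. In both cases $\mathcal A_\infty(\chi u)\in C^{0,\alpha}_{\delta+2}$. The fundamental solution of $\mathcal A_\infty$ is homogeneous of degree $-1$. Since $0<\delta<1$, convolution with it maps $C^{0,\alpha}_{\delta+2}$ into $C^{2,\alpha}_\delta$. Hence $\chi u$ differs from an element of $C^{2,\alpha}_\delta$ by an entire solution of sublinear growth, which is a constant. In the first case the constant is zero. Both assertions follow. □

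For vector fields in $\mathcal H$,

$$\|\mathcal K\xi\|^2=2\|\nabla\xi\|^2+2\|\mathrm{div}\,\xi\|^2-2\int\mathrm{Ric}(\xi,\xi),$$

and the last term is compact. Let $\mathcal H_+$ be $\mathcal H$ enlarged by the three translations $\chi\partial_i$. The only invariant Killing fields of $g_\rho$ are the rotations of $S^2$, and these do not lie in $\mathcal H_+$. Hardy's inequality and compactness therefore give the Korn inequality

$$\|\xi\|_{\mathcal H_+}\le C\|\mathcal K\xi\|.\tag{4.1}$$

Let $\Xi$ be the three-dimensional orthogonal complement of $\mathcal H$ in $\mathcal H_+$ for the product $(\mathcal K\cdot,\mathcal K\cdot)$. By Lemma 4.1, $\mathcal K^*\mathcal K$ is invertible on the decaying spaces. Thus $\Xi$ depends analytically on $\rho$, and it consists of all solutions of $\mathcal K^*\mathcal K\xi=0$ with $\xi=O(r^{1-\delta})$. Let $\Pi$ be the $L^2$ projection onto $r^{-1}\mathcal K\Xi$. Our gauge conditions are

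$$\mathcal K^*h=0,\qquad\Pi(h/r)=0,\qquad\mathcal G^*(a,\phi)=0.\tag{4.2}$$

The second one fixes the position of the black hole.

Let $\mathcal E=(\mathcal E_g,\mathcal E_{A,\Phi})$ be the Euler–Lagrange expression of (2.1) at (3.1), normalized so that the first variation is $(\mathcal E,\cdot)$. Define

$$\mathcal F(\rho,s,u)=\Big(\mathcal E_g+\kappa^{-1}\big[\mathcal K\mathcal K^*h+r^{-1}\Pi(h/r)\big],\ \ \mathcal E_{A,\Phi}+\mathcal G\mathcal G^*(a,\phi)\Big).\tag{4.3}$$

Each term of the massive equations contains a massive factor, and the massive fields enter the massless equations at least quadratically. It follows that $\mathcal F$ is an analytic map into $\mathcal Y$ for small $(s,u)\in\mathbb R\times\mathcal X$. Also $\mathcal F(\rho,0,0)=0$.

The derivative $D_u\mathcal F$ is symmetric, because the boundary terms at infinity are $O(r^{1-2\delta})$. Hence $\mathcal F$ is the $u$-gradient of

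$$I(\rho,s,u)=\int_0^1\big(\mathcal F(\rho,s,tu),u\big)\,dt.\tag{4.4}$$

When $s=0$ and (4.2) holds, $I$ is the action relative to the Reissner–Nordström solution of the same temperature and charge.

**Theorem 4.2.** *Let $\rho$ range over a compact subset of $(Q,\infty)$. Every sufficiently small solution of $\mathcal F(\rho,s,u)=0$ satisfies (4.2) and defines a static black hole of charge $n$. Solutions of the equation linearized at $(s,u)=0$ also satisfy (4.2).*

**Proof.** The principal symbol of the linearized Einstein operator at a covector $k\neq0$ is symmetric. Its kernel consists of the tensors $k\otimes\xi+\xi\otimes k$, which form the range of the symbol of $\mathcal K$. The same is true of the Yang–Mills operator and $\mathcal G$. Thus (4.3) is elliptic for small $(s,u)$. Its solutions are smooth, and they are analytic near $y=0$.

Put $\lambda=\mathcal G^*(a,\phi)$, so that $\mathcal E_{A,\Phi}=-\mathcal G\lambda$. Gauge invariance of (2.1) gives

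$$\big(\mathcal G\lambda,\ \mathcal G\lambda+(-[a,\lambda],\lambda\phi)\big)=0.$$

Write $\lambda^T$ for the $T$-component of $\lambda$. By Hardy's inequality and the mass terms, $\|\mathcal G\lambda\|$ controls $\|\lambda^T/r\|$ and $\|\lambda-\lambda^T\|$. Since $[T,T]=0$, the norm of $([a,\lambda],\lambda\phi)$ is at most $C\|u\|_{\mathcal X}\|\mathcal G\lambda\|$. Hence $\lambda=0$, and the matter equations hold.

The Bianchi identity now gives $(\mathcal E_g,L_\eta g)=0$ for all $\eta\in\mathcal H_+$. There is no boundary term, since $\mathcal E_g=O(r^{-2-\delta})$. Put $\xi=\mathcal K^*h\in\mathcal H$, and write $\Pi(h/r)=r^{-1}\mathcal K\zeta$ with $\zeta\in\Xi$. Then

$$(\mathcal K\xi+r^{-2}\mathcal K\zeta,\ L_\eta g)=0,\qquad\|L_\eta g-\mathcal K\eta\|\le C\epsilon\|\eta\|_{\mathcal H_+},$$

where $\epsilon=|s|+\|u\|_{\mathcal X}$. The choice $\eta=\xi$ and (4.1) give $\|\xi\|_{\mathcal H_+}\le C\|\zeta\|_{\mathcal H_+}$. The choice $\eta=\zeta$ and the relation $(\mathcal K\xi,\mathcal K\zeta)=0$ then give $\|\zeta\|^2_{\mathcal H_+}\le C\epsilon\|\zeta\|^2_{\mathcal H_+}$.

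So $\xi=\zeta=0$ and $\mathcal E=0$. Proposition 3.1 applies, and the required decay is built into $\mathcal X$. The linear statement is the same argument with $\epsilon=0$. □

**Proposition 4.3.** *The operator $L(\rho)=D_u\mathcal F(\rho,0,0)$ is the direct sum of a massless part $L_0$ and a massive part $L_1$. Each is Fredholm of index zero, and its range is the annihilator of its null space.*

**Proof.** The splitting follows from the absence of linear massive terms in (2.1). Lemma 4.1 applies to $L_0$.

In $L_1$, the gauge term cancels the first-order coupling between $a$ and $\phi$. This leaves $\nabla^*\nabla+\mathsf M+O(r^{-2})$, where the last term has order zero and $\mathsf M$ is parallel, with eigenvalues among $m^2,m_Z^2,m_H^2$. The operator $\nabla^*\nabla+\mathsf M:C^{2,\alpha}\to C^{0,\alpha}$ is invertible, by the maximum principle and Schauder estimates. The remaining term is compact, as are the terms produced by conjugation with $r^3$. So the index is zero, and symmetry identifies the range. □

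## 5. Linearized Problem

We begin with a linear version of Israel's theorem.

**Proposition 5.1.** *A massless solution $(s,h,a)$ of $s\,\partial_s\mathcal F+L_0(h,a)=0$ is determined by the first-order change $\dot\rho$ in the area radius of the horizon, and $s=2\beta\beta'\dot\rho$. In particular, $L_0$ is invertible if $\rho^2\ne3Q^2$.*

**Proof.** By Theorem 4.2, the linearized Einstein–Maxwell equations and (4.2) hold. We may treat each angular momentum $\ell$ separately. Put $\Lambda=\ell(\ell+1)$.

Let $\ell=0$. Then $da=0$. Subtract $\dot\rho\,\partial_\rho g_\rho$ from the metric perturbation. The remaining change in the area radius vanishes at the horizon, so it is removed by a smooth radial field $\xi=O(r^{1-\delta})$. For a metric $\tilde N^2d\tau^2+dr^2/\tilde f+r^2d\Omega^2$, the equations are

$$(r\tilde f)'=1-Q^2/r^2,\qquad(\tilde N^2/\tilde f)'=0.$$

Smoothness at $r=\rho$ fixes both constants of integration. Thus $h+s\chi d\tau^2=\dot\rho\,\partial_\rho g_\rho+\mathcal K\xi$, and comparison at infinity gives $s=2\beta\beta'\dot\rho$.

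Let $\ell\ge1$, and put $t=\beta\tau$. The Maxwell equations say that $N$ times the magnetic field is a gradient. Normalize its potential $\psi$ so that $\psi=Q/r$ for (2.3). Since $N$ vanishes on the horizon, $\psi$ is constant there. With $\gamma=N^2g_\Sigma$, the static equations take the standard form [5]

$$\mathrm{Ric}(\gamma)=2N^{-2}(dN\otimes dN-d\psi\otimes d\psi),\qquad\Delta_\gamma\log N=N^{-2}|d\psi|_\gamma^2.\tag{5.1}$$

For (2.3) we have $\gamma=dr^2+D\,d\Omega^2$, where $D=r^2f$. The linearization of (5.1) splits into axial and polar parts.

We use the gauge of Regge and Wheeler [20]. For $\ell\ge2$, subtracting some $\mathcal K\xi$ removes the trace-free angular part of $h$ and the polar part of its mixed components. The field $\xi$ is a differential expression in $h$. It is therefore smooth and $O(r^{1-\delta})$. The remaining axial part is a multiple $h_1(r)$ of the symmetric product of $dr$ and $*dY_\ell$, with $Y_\ell$ a spherical harmonic. The Codazzi equation gives $(\Lambda-2)h_1=0$. For $\ell=1$ the axial part is removed by an $r$-dependent rotation, found by integrating from infinity.

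The polar part is tangent to

$$fe^{2\nu Y_\ell}dt^2+f^{-1}e^{2\omega Y_\ell}dr^2+r^2e^{2kY_\ell}d\Omega^2,\qquad\psi=Q/r+\psi_1Y_\ell.$$

For $\ell\ge2$, the trace-free angular part of (5.1) gives $\nu+\omega=0$. For $\ell=1$ we arrange this by a radial field with component $Y_\ell\int_\rho^r(\nu+\omega)\,dr$. We then remove the mixed components by a tangential field, integrating from infinity. Both fields are smooth and $O(r^{1-\delta})$. In all cases $\nu$ and $k$ are smooth on $[\rho,\infty)$ and tend to zero.

Now $\gamma=dr^2+De^{2\vartheta Y_\ell}d\Omega^2$, with $\vartheta=\nu+k$. The angular trace of (5.1) reads $(D\vartheta)''=\Lambda\vartheta$. Since $D''=2$, this is

$$(D^2\vartheta')'=(\Lambda-2)D\vartheta.$$

Hence $D^2\vartheta\vartheta'$ is non-decreasing, and it vanishes at $\rho$. So $\vartheta^2$ is non-decreasing, which forces $\vartheta=0$.

The mixed components of (5.1) and its second equation now give

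$$2Q\psi_1=-r^2f'\nu,\qquad(D\nu')'-\Lambda\nu=-2Q\psi_1'-2Q^2r^{-2}\nu.$$

Because $(r^2f')'=2Q^2/r^2$, these combine to $f(r^2\nu')'=\Lambda\nu$. Also $\psi_1(\rho)=0$ implies $\nu(\rho)=0$. The maximum principle gives $\nu=0$.

We have shown that if $\dot\rho=0$, then each component of $h$ equals $\mathcal K\xi$ for some $\xi=O(r^{1-\delta})$. The first condition in (4.2) gives $\xi\in\Xi$, and the second gives $h=0$. Then $d^*da=0$, and integration by parts gives $da=0$. So $a=d\lambda$, where $\lambda$ is harmonic and $O(r^{1-\delta})$. By Lemma 4.1(b) and the maximum principle, $\lambda$ is constant. □

We turn to the massive part. Let $\mathcal P$ be the space of holomorphic $\mathcal L$-valued $(1,0)$-forms on $S^2$. These are the holomorphic sections of a line bundle of degree $n-2$. In a stereographic coordinate $z$ they correspond to polynomials of degree at most $n-2$. Thus each $p\neq0$ has $n-2$ zeros, counted with multiplicity. The zeros may be placed arbitrarily, and they determine $p$ up to a factor. The following modes were found in [16], [18]. We need to know that there are no others.

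**Proposition 5.2.** *The null space of $L_1$ is nontrivial if and only if*

$$-(fw')'+(m^2-b/r^2)\,w=0\tag{5.2}$$

*has a nonzero solution that is regular at $\rho$ and decays at infinity. In that case $w(\rho)\ne0$, and*

$$\ker L_1=\{\mathbf v(p):=(0,\ w(r)p,\ 0):\ p\in\mathcal P\}.$$

**Proof.** A null vector satisfies (4.2), so it is a null vector of the gauge-invariant second variation of (2.1). Subtract $\mathcal G\lambda$, with $\lambda\in\mathfrak z\oplus\mathfrak w$, to make $\phi$ a real multiple of $\Phi_0$. The second variation then splits into three parts. The parts belonging to $\phi$ and to $\mathfrak z$ are positive definite.

Write the $\mathfrak w$-component of $a$ as $W_r\,dr+W_S$, with $W_S$ tangential. Its part of the second variation is $2\pi\beta$ times

$$\int_\rho^\infty\Big\{r^{-2}\mathfrak q(W_S)+f\|\partial_rW_S-d_0W_r\|^2+m^2\big(\|W_S\|^2+r^2f\|W_r\|^2\big)\Big\}dr.\tag{5.3}$$

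Here the norms and $d_0$ refer to the unit sphere, and

$$\mathfrak q(W)=\|d_0W\|^2-b\|W^{1,0}\|^2+b\|W^{0,1}\|^2.$$

The form $\mathfrak q$ is the Hessian of the Yang–Mills functional of $S^2$ at $A_0$. Hence the forms $d_0\lambda$ lie in its null space.

On $(1,0)$-forms the kernel of $\partial^*$ is $\mathcal P$. So if $W\perp\mathcal P$, then $W^{1,0}=\partial\lambda$ for some $\lambda$, and $W-d_0\lambda$ has type $(0,1)$. Therefore $\mathfrak q(W)=\mathfrak q(W-d_0\lambda)\ge0$.

The elements of $\mathcal P$ are closed and co-closed. Consequently (5.3) is the direct sum of a positive definite form and

$$\int_\rho^\infty\big\{f\|\partial_rW_0\|^2+(m^2-b/r^2)\|W_0\|^2\big\}dr,\qquad W_0(r)\in\mathcal P.\tag{5.4}$$

This gives (5.2). Its indicial roots at $\rho$ are both zero, so the regular solution is unique up to a factor and does not vanish at $\rho$. A decaying solution decays exponentially. Finally, $\mathcal G^*(wp,0)=0$, so the subtracted term satisfies $\mathcal G^*\mathcal G\lambda=0$ and vanishes. □

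We call $\rho$ *critical* if (5.2) has such a solution.

**Lemma 5.3.** *Assume (1.1). The critical radii form a sequence $\sqrt b/m>\rho_1>\rho_2>\cdots\to Q$. At each of them,*

$$\frac{d}{d\rho}\big(L(\rho)\mathbf v(p),\mathbf v(p)\big)>0\quad\text{for }p\ne0.\tag{5.5}$$

*At $\rho_1$ we may take $w>0$, and $m^2\rho_1^2\ge b/4-3$.*

**Proof.** With $r=\rho x$, the radial form in (5.4) is $\rho^{-1}$ times

$$\int_1^\infty\Big\{\Big(1-\frac1x\Big)\Big(1-\frac{Q^2}{\rho^2x}\Big)w_x^2+\Big(m^2\rho^2-\frac b{x^2}\Big)w^2\Big\}dx.\tag{5.6}$$

This has a strictly positive derivative in $\rho$. At a null vector, the derivative of a form does not depend on how the vector is continued in $\rho$. This proves (5.5).

For $\rho>Q$ the essential spectrum of (5.6) is $[m^2\rho^2,\infty)$. The eigenvalues below it are simple, continuous and strictly increasing in $\rho$. They are all positive when $m^2\rho^2\ge b$.

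For $\rho=Q$ and $x$ near $1$, the integrand is asymptotic to $(x-1)^2w_x^2+(m^2Q^2-b)w^2$. The constant in Hardy's inequality

$$\int(x-1)^2w_x^2\ge\frac14\int w^2$$

is sharp, and the inequality is invariant under dilation about $1$. By (2.4), the form is therefore negative on infinitely many test functions with disjoint supports. So the number of negative eigenvalues tends to infinity as $\rho\downarrow Q$. This gives the sequence $\rho_j$.

At $\rho_1$ the form is non-negative and $w$ is its ground state. Testing with $(2-x)_+$ gives $1+m^2\rho_1^2/3-b/12\ge0$. □

**Remark 5.4.** For $n\ge3$, condition (1.1) is also necessary for a critical radius to exist. Suppose that $m^2Q^2\ge b-\frac14$, which is at least $1$. Put $\rho=Q$ and $w=x\tilde w$ in (5.6). Hardy's inequality bounds the result below by

$$\int\big[m^2Q^2(x^2-1)-2(x-1)x^{-2}\big]\tilde w^2\,dx\ge0.$$

Hence the form is positive for every $\rho>Q$.

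## 6. Symmetry-Breaking Bifurcation

Let $\hat G$ be the compact group of unitary, connection-preserving automorphisms of $\mathcal L$ that cover rotations of $S^2$. It is an extension of $SO(3)$ by the constant phases. It fixes the trivial solutions and commutes with $\mathcal K$, $\mathcal G$ and $\Pi$. Thus it preserves $I$. Its action on $\mathcal P$ is irreducible.

Fix a critical radius $\rho_*$. If $\rho_*^2\ne3Q^2$, we set $s=0$. By Propositions 5.1 and 5.2, the Hessian of $I$ then has null space $\mathbf v(\mathcal P)$.

If $\rho_*^2=3Q^2$, we include $s$ among the unknowns and seek critical points of $I$ in $(s,u)$. The operator in Proposition 5.1 has index one and a null space of dimension at most one. So it is surjective, and its null space is spanned by some $(0,u_0)$. Surjectivity implies $(\partial_s\mathcal F,u_0)\ne0$. The massless Hessian

$$(s,u)\mapsto\big((\partial_s\mathcal F,u),\ s\,\partial_s\mathcal F+L_0u\big)$$

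is therefore invertible. Again the full null space is $\mathbf v(\mathcal P)$.

In either case, the equivariant Liapunov–Schmidt reduction for potential operators [15] applies. It gives an analytic, $\hat G$-invariant function $\Psi(\rho,p)$ near $(\rho_*,0)\in\mathbb R\times\mathcal P$. The critical points of $\Psi(\rho,\cdot)$ correspond to the small critical points of $I$, with

$$|s|+\|u-\mathbf v(p)\|_{\mathcal X}=O\big(\|p\|^2+|\rho-\rho_*|\,\|p\|\big).\tag{6.1}$$

Phase invariance, irreducibility and (5.5) give

$$\Psi(\rho,p)=\tfrac12\mu(\rho)\|p\|^2+P(p)+O\big(|\rho-\rho_*|\,\|p\|^4+\|p\|^6\big),\tag{6.2}$$

where $P$ is a quartic form, $\mu(\rho_*)=0$ and $\mu'(\rho_*)>0$.

Let $\Gamma\subset SO(3)$ preserve the zeros of some $p_0\ne0$, with their multiplicities. Each element of $\Gamma$ has a unique lift to $\hat G$ that fixes $p_0$. We denote the fixed-point space of these lifts by $\mathcal P^\Gamma$.

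**Theorem 6.1.** *For every small $\varepsilon>0$ there is a static black hole of charge $n$, on which $\Gamma$ acts by isometries, such that*

$$\rho=\rho_*+O(\varepsilon^2),\qquad u=\varepsilon\,\mathbf v(p_\varepsilon)+O(\varepsilon^2),\qquad p_\varepsilon\in\mathcal P^\Gamma,\quad\|p_\varepsilon\|=1.$$

*If $\mathcal P^\Gamma=\mathbb Cp_0$, these solutions form an analytic curve with $p_\varepsilon=p_0/\|p_0\|$.*

**Proof.** For $p$ in the unit sphere of $\mathcal P^\Gamma$, consider

$$(\rho,t)\mapsto\varepsilon^{-2}\Psi(\rho,\varepsilon\sqrt t\,p)-\tfrac12\mu'(\rho_*)(\rho-\rho_*).$$

This function is analytic and even in $\varepsilon$. At $\varepsilon=0$ it has a non-degenerate critical point at $(\rho_*,1)$. The critical point continues analytically to small $\varepsilon$, uniformly in $p$.

Choose $p_\varepsilon$ to maximize the critical value over the sphere. At the resulting point, both the radial and the tangential derivatives of $\Psi(\rho,\cdot)$ on $\mathcal P^\Gamma$ vanish. By invariance, the full gradient lies in $\mathcal P^\Gamma$, so it vanishes too. Theorem 4.2 and (6.1) complete the construction.

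If $\mathcal P^\Gamma$ is a complex line, its unit sphere is one phase orbit, and any fixed $p$ will do. □

Call $p\ne0$ *axial* if all its zeros lie in one pair of antipodal points.

**Proposition 6.2.** *Consider a sequence of solutions with $\rho_i\to\rho_*$, $s_i\to0$ and $u_i/\varepsilon_i\to\mathbf v(p)$, where $\varepsilon_i\to0$ and $p\neq0$ is not axial.*

*(a) For large $i$, every Killing field of the exterior spacetime is a constant multiple of $\partial_t$.*

*(b) If a second such sequence, with limit $\tilde p$, is termwise isometric to the first, then the zero sets of $p$ and $\tilde p$ are congruent under $O(3)$.*

**Proof.** By (2.2), the scalar curvatures satisfy

$$\varepsilon_i^{-2}R_i\to\kappa m^2\,r^{-2}w(r)^2\,|p|^2\quad\text{in }C^1_{\rm loc}(\mathcal M).\tag{6.3}$$

Suppose (a) fails along a subsequence. Choose Killing fields whose 1-jets at a fixed point have unit length and are orthogonal to the 1-jet of $\partial_t$. The 1-jet of a Killing field obeys a linear ordinary differential equation along curves, with coefficients given by the connection and the curvature. So a subsequence converges locally to a Killing field of (2.3) that is not a multiple of $\partial_t$.

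The rotational part of this limit is nonzero, and by (6.3) it annihilates $|p|^2$. The finite zero set of $p$ must then lie on its axis. This is a contradiction.

For (b), an isometry preserves the direction of $\partial_t$, by (a). It therefore induces an isometry of the spatial metrics, and hence of the horizon spheres. A subsequence of the latter converges to an element of $O(3)$. Since $w(\rho_*)\ne0$, (6.3) shows that this element takes $|p|^2/\max|p|^2$ to $|\tilde p|^2/\max|\tilde p|^2$. □

**Examples.**

I. *Dihedral groups.* Write $n-2=2j+k$, with $k\ge3$ and $0\le j<k$. Take $p_0=z^j(1+z^k)$ and $\Gamma=D_k$. The zeros are a regular $k$-gon on the equator, together with the two poles, each of multiplicity $j$. An element of $\mathcal P^\Gamma$ contains only powers congruent to $j$ modulo $k$, that is, $z^j$ and $z^{j+k}$. The rotation $z\mapsto1/z$ makes their coefficients equal. So $\mathcal P^\Gamma=\mathbb Cp_0$, and $p_0$ is not axial.

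II. *Polyhedral groups.* These groups preserve no axis, so for $n>2$ no element of $\mathcal P^\Gamma$ is axial. A suitable $p_0$ exists whenever $n-2$ is a sum of orbit sizes:

| $\Gamma$ | exceptional orbit sizes | charges $n$ |
|---|---|---|
| tetrahedral | $4,4,6$ | every even $n\ge6$ |
| octahedral | $6,8,12$ | $8$, $10$, every even $n\ge14$ |
| icosahedral | $12,20,30$ | $14,22,26,32,\dots$, every even $n\ge62$ |

If $n-2<|\Gamma|$, there are only finitely many invariant configurations of zeros, so $\mathcal P^\Gamma$ is a line.

III. *Axial groups.* The choice $p_0=z^j$, $\Gamma=SO(2)$ gives a curve of axisymmetric black holes for each $0\le j\le n-2$.

We can now state the main result.

**Theorem 6.3.** *Consider the Einstein–Weinberg–Salam or the Einstein–Georgi–Glashow theory, with arbitrary positive couplings. Let $n\ge5$ satisfy (1.1).*

*(a) From each of the infinitely many critical radii there bifurcate at least $\lfloor n/3\rfloor$ analytic curves of static, asymptotically flat black holes of charge $n$ whose Killing fields are the constant multiples of $\partial_t$. Near the bifurcation point, solutions on different curves are not isometric.*

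*(b) For the charges in the table, there are such black holes with tetrahedral, octahedral or icosahedral symmetry.*

*(c) At least $\frac13\lfloor n/3\rfloor$ mutually non-isometric black holes of this kind have the same mass and charge.*

**Proof.** Example I allows $0\le j\le(n-3)/3$, except for $j=1$ when $n=6$. In that case we use the tetrahedron instead. This gives $\lfloor n/3\rfloor$ curves. Their zero sets are distinguished by cardinality and by whether they lie in a plane. Theorem 6.1 and Proposition 6.2 give (a). With Example II they give (b).

The Komar mass is a multiple of the flux of $\nabla N$ at infinity. By the equation for $N$, it is a horizon term plus an integral of the matter fields. It is thus continuous along each curve, and tends to the Reissner–Nordström mass $M_*$ at the bifurcation point.

Take initial segments of the curves on which (a) holds. On each, the mass is constant, or covers an interval $(M_*,M_*+\epsilon)$, or covers an interval $(M_*-\epsilon,M_*)$. One of these alternatives occurs for at least a third of the curves. This proves (c). □

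## 7. The Solutions of Least Action

We now impose no spatial symmetry and ask which solutions have the least action. We restrict to the Weinberg–Salam theory and to $\rho_*=\rho_1$. If $g_w$ denotes the $SU(2)$ coupling, then

$$m^2=\tfrac12g_w^2v^2,\qquad(g_w^2-e^2)\,m_Z^2=g_w^2m^2.\tag{7.1}$$

Assume $m_H>m_Z$, as is the case in nature, and put

$$\theta=\frac{m^2}{m_Z^2+5m^2}-\frac{m^2}{m_H^2+5m^2}\in(0,\tfrac15).$$

**Theorem 7.1.** *There is an absolute constant $c>0$ with the following property. Suppose that*

$$n>(32/\theta)^2,\qquad\kappa m^2n\le c\,\theta^2e^2.\tag{7.2}$$

*Let $\rho<\rho_1$ be close to $\rho_1$. Then $I(\rho,0,\cdot)$ attains a negative minimum on the set of all zeros of $\mathcal F(\rho,0,\cdot)$ in a fixed small neighborhood of $0$. Every minimizer is a static black hole whose Killing fields are the constant multiples of $\partial_t$.*

The proof compares $P$ with the $L^4$ norm. For $c\le1$, (7.2) implies (1.1) and $b\ge60$. Put $q=Q/\rho_1$. Lemma 5.3 gives

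$$b/5\le m^2\rho_1^2\le b,\qquad q^2\le5c\,\theta^2/4.\tag{7.3}$$

For small $c$ we thus have $\rho_1^2>3Q^2$, and $s=0$. Let $W=wp$ and $\sigma=|W|^2=w^2|p|^2/r^2$. In this section $C$ denotes absolute constants.

**Lemma 7.2.** *The function $E=|d_0W|^2+(m^2+b/r^2)|W|^2$ satisfies $\|rE\|\le C(b/\rho_1)\|\sigma\|$.*

**Proof.** We have $|d_0W|^2=fw'^2|p|^2/r^2$. It therefore suffices to bound the integrals of $f^2w'^4$, $m^4w^4$ and $b^2r^{-4}w^4$ by

$$C(b/\rho_1)^2\int r^{-2}w^4\,dr.$$

The third bound is immediate. Multiplying (5.2) by $w^3$ and integrating gives $m^2\int w^4\le b\int r^{-2}w^4$. With (7.3), this proves the second.

The function $fw'$ vanishes at both ends, and by (5.2) it first decreases and then increases. So $w'\le0$. Since $f'>0$, integration by parts gives

$$\int f^2w'^4=-3\int fw'^2\Big(m^2-\frac b{r^2}\Big)w^2+\int ff'ww'^3\le3\int fw'^2\,\frac{b\,w^2}{r^2}.$$

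The Cauchy–Schwarz inequality reduces the first bound to the third. □

**Lemma 7.3.** *If $c$ is small enough, then*

$$\frac{\theta}{16}\,g_w^2\|\sigma\|^2\le P(p)\le\frac14\,g_w^2\|\sigma\|^2.$$

**Proof.** Let $I_3$ and $I_4$ be the cubic and quartic terms of $I$, and put $J=DI_3(\mathbf v(p))$. By phase invariance, $J$ involves only the neutral fields: the massless fields, those in $\mathfrak z$ and $\mathfrak z\Phi_0$, and the Higgs field in $\mathbb R\Phi_0$. The operator $L$ is invertible on these, and the reduction gives

$$P(p)=I_4(\mathbf v(p))-\tfrac12(J,L^{-1}J).\tag{7.4}$$

Let $\mathrm{vol}$ be the area form of the spheres of radius $r$. Since $W$ has type $(1,0)$,

$$\tfrac12[W\wedge W]=\tfrac12\sigma\,T'\,\mathrm{vol},$$

where $T'\in\mathbb RT\oplus\mathfrak z$ has components of lengths $e$ and $e_Z=(g_w^2-e^2)^{1/2}$. Thus $I_4=g_w^2\|\sigma\|^2/8$. For neutral $a$, the cubic term $(d_0W,[a\wedge W])$ vanishes, because $w$ is real. We estimate the three contributions to the last term of (7.4) in turn.

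*Massless fields.* Put $h=\sqrt\kappa\,\tilde h$ and measure lengths in units of $\rho_1$. The form of $L_0$ on $\mathcal H$ then depends only on $q$. It is continuous up to $q=0$, and the coupling between $\tilde h$ and $a$ is $O(q)$. At $q=0$ it is invertible, by the proof of Proposition 5.1 with $Q=0$. So its inverse, and those of its two diagonal blocks, are uniformly bounded for small $q$.

The metric part of $J$ is the quadratic stress tensor of $W$, which is bounded pointwise by $CE$. By Lemma 7.2, its norm as a functional of $\tilde h$ is at most $C\sqrt\kappa\,\|rE\|\le Ceq\|\sigma\|$. Regard the $T$-component of $a$ as a real 1-form. Up to an error $Ce^2q\|\sigma\|^2$, the massless contribution is then

$$\min_a\Big\{\tfrac12\|da\|^2+\tfrac12\|d^*a\|^2+\tfrac e2(da,\sigma\,\mathrm{vol})\Big\}\in\Big[-\tfrac18e^2\|\sigma\|^2,\ 0\Big].$$

*The $Z$ field.* The operator $L$ is positive on the neutral massive fields, so their contribution is a minimum. Differentiating the identity expressing gauge invariance twice, and using $L\mathbf v(p)=0$, gives $(J,\mathcal G\lambda)=0$. We may therefore drop the gauge term and take $\phi=\varphi\Phi_0$ with $\varphi$ real. The $Z$ contribution is non-positive and equals

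$$\min_Z\Big\{\tfrac12\big\|dZ+\tfrac12e_Z\sigma\,\mathrm{vol}\big\|^2+\tfrac12m_Z^2\|Z\|^2\Big\}-\tfrac18e_Z^2\|\sigma\|^2.$$

Discard the non-tangential components and minimize on each sphere. By (7.1), the minimum displayed is at least

$$\tfrac18g_w^2m^2\big(\sigma,(m_Z^2-r^{-2}\Delta_S)^{-1}\sigma\big).$$

*The Higgs field.* Its contribution is also non-positive. Discarding radial derivatives gives

$$\min_\varphi\big\{v^2(\|d\varphi\|^2+m_H^2\|\varphi\|^2)+m^2(\varphi,\sigma)\big\}\ge-\tfrac18g_w^2m^2\big(\sigma,(m_H^2-r^{-2}\Delta_S)^{-1}\sigma\big).$$

Put $\Theta(x)=m^2(m_Z^2+x)^{-1}-m^2(m_H^2+x)^{-1}$. Adding the contributions, we obtain

$$\tfrac18g_w^2\big(\sigma,\Theta(-r^{-2}\Delta_S)\sigma\big)-Ce^2q\|\sigma\|^2\le P(p)\le\big(\tfrac18g_w^2+Ce^2q\big)\|\sigma\|^2.\tag{7.5}$$

Away from the zeros of $p$ we have $\Delta_S\log|p|^2=-(n-2)$. Multiplying by $|p|^4$ and integrating gives

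$$\int_{S^2}\big|\nabla|p|^2\big|^2=(b-1)\int_{S^2}|p|^4.$$

The function $\Theta$ is convex and decreasing, and $b/r^2\le5m^2$ by (7.3). Apply Jensen's inequality to the spectral measure of $|p|^2$ on each sphere. It gives

$$\big(\sigma,\Theta(-r^{-2}\Delta_S)\sigma\big)\ge\Theta(5m^2)\|\sigma\|^2=\theta\|\sigma\|^2.$$

Finally $e<g_w$, and by (7.3) we can choose $c$ so that $Cq\le\theta/16$. The lemma follows from (7.5). □

**Proof of Theorem 7.1.** Give $S^2$ total measure one, and let $\int|p|^2=1$. Note that $\|\sigma\|^2$ is a fixed multiple of $\int|p|^4$.

The space $\mathcal P$ has complex dimension $n-1$. By homogeneity, evaluation at any point has squared norm $n-1$. The average of $\int|p|^4$ over the unit sphere of $\mathcal P$ is therefore $2(n-1)/n<2$.

If $p$ is axial, it is a monomial after a rotation. Then $|p|^2$ is a beta density, proportional to $t^j(1-t)^{n-2-j}$, in the uniformly distributed height $t\in[0,1]$. Its variance is less than $1/(4n)$. By Chebyshev's inequality, some interval of length $2/\sqrt n$ carries at least $3/4$ of its mass. The Cauchy–Schwarz inequality gives $\int|p|^4>\sqrt n/4$.

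By (7.2), $(\theta/16)(\sqrt n/4)>1/2$. Lemma 7.3 now shows that the minimum $P_{\min}$ of $P$ on the unit sphere is positive and is attained at no axial $p$.

For $\rho<\rho_1$ close to $\rho_1$ we have $\mu(\rho)<0$. By (6.2), the minimum of $\Psi(\rho,\cdot)$ on a small closed ball equals

$$-\frac{\mu(\rho)^2}{16P_{\min}}\,(1+o(1)).$$

Its minimizers satisfy $\|p\|^2=O(|\mu|)$, so they are interior critical points. They thus give exactly the small solutions of least action. As $\rho\uparrow\rho_1$, their directions accumulate only at minimizers of $P$. Proposition 6.2(a) and (6.1) finish the proof. □

## 8. Concluding Remarks

For the measured constants, $\kappa m^2\approx1.1\times10^{-33}$ and $e^2\approx0.09$. Condition (1.1) then holds up to $n\approx3\times10^{32}$, and Theorem 6.3 applies to every $n\ge5$ in that range. By Remark 5.4, there is no charged zero mode beyond it.

The measured masses give $\theta\approx0.024$, so the first condition in (7.2) holds for $n\ge2\times10^6$. At that charge the second holds provided $c\ge10^{-22}$. We have not computed $c$, which depends only on the linearized Einstein–Maxwell operator near the Schwarzschild metric. Theorem 7.1, unlike Theorem 6.3, is therefore not asserted for the measured value of Newton's constant.

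The comparison in Theorem 7.1 is among solutions near Reissner–Nordström in the gauge (4.2), at equal temperature and charge. This class includes the axisymmetric curves of Example III. We make no claim about dynamical stability.

Our branches are local, whereas those of [11] are global. A global continuation would require a gauge condition that remains valid far from the trivial solution.
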